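\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,stmaryrd,enumerate}
\usepackage[round]{natbib}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\real}{\mathbb{R}}
\newcommand{\Id}{\mathsf{Id}}
\newcommand{\OF}{\mathsf{F}}
\newcommand{\OG}{\mathsf{G}}
\newcommand{\OT}{\mathsf{T}}
\newcommand{\OS}{\mathsf{S}}
\newcommand{\Read}{\mathsf{Read}}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\clip}{\operatorname{clip}}
\newcommand{\WP}[2]{\llbracket #1,#2\rrbracket}
\newcommand{\mcG}{\mathcal{G}}
\newcommand{\mcD}{\mathcal{D}}
\newcommand{\bigO}{\mathcal{O}}
\newcommand{\eps}{\varepsilon}

\title{A Superpolynomial Lower Bound for Finding Zeros\\ of Non-Euclidean Monotone Operators}
\author{Claude}
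\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Fixed points of contractions on $\real^n$ can be approximated in time polynomial in $n$ and in the number of bits of accuracy when the norm is Euclidean and, by a recent breakthrough, when it is the $\ell_\infty$ norm. This paper proves that no black-box algorithm achieves this for general norms. Every randomized algorithm that may evaluate both the operator and the norm needs $n^{\Omega(\log n/\log\log n)}$ evaluations to approximate the zero of a Lipschitz, strongly monotone operator with condition number $2^{n+1}$. The hard operators have the form $\Id-\OT$, where $\OT$ is a contraction on all of $\real^n$, and the norm is known in advance up to a factor $\log n$. The proof combines $m$ independent contractions into one that forces them to be solved in sequence, while the dimension is multiplied by only a polylogarithmic factor.
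\end{abstract}

\section{Introduction}

\textit{Problem description and motivation:}
\citet{DJPB24} showed that the basic iterations of monotone operator theory converge in arbitrary finite-dimensional normed spaces. If $\OF$ is strongly monotone with parameter $c$ and Lipschitz with constant $\ell$ with respect to (w.r.t.) some norm, then the forward step method approximates its zero to accuracy $\eps$ in a number of steps polynomial in $\kappa=\ell/c$ and $\log(1/\eps)$. In Euclidean space much more is true, since cutting-plane methods need only $\operatorname{poly}(n,\log\kappa,\log(1/\eps))$ steps. The difference is decisive when $\kappa$ is exponential in the size of the problem, as it is for stochastic games. We ask whether this part of the Euclidean theory also extends. Does monotonicity w.r.t.\ a norm that we can evaluate suffice for a polynomial-time algorithm? We prove that it does not.

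\textit{Literature review:}
Most of the literature concerns the case $\OF=\Id-\OT$ with $\OT$ a contraction. Polynomial-time algorithms for the Euclidean norm are due to \citet{STW93} and \citet{HKS99}. \citet{CLY24} proved that polynomially many evaluations of $\OT$ suffice for the $\ell_\infty$ norm if all other computation is free. \citet{HLSW25} extended this to every $\ell_p$ norm and asked about general norms. Efficient algorithms followed in 2026. \citet{DFZ26} obtained polynomial time for fixed even $p$. For $\ell_\infty$, the subexponential algorithm of \citet{FH26} and the quasipolynomial algorithm of \citet{SF26} were superseded by the polynomial-time algorithm of \citet{OAI26}; see the exposition by \citet{F26}. These algorithms all use the geometry of the particular norm.

Known lower bounds for contractions in a norm are compatible with a polynomial-time algorithm. Those of \citet{CC23} concern Mann-type iterations. The bound $\Omega(1/\eps)$ of \citet{DGM26} holds for all algorithms, but requires dimension $\Omega(1/\eps)$. Hardness is known for larger or different classes: continuous maps \citep{HPV89}, contractions in a metric that is part of the input and need not come from a norm \citep{DTZ18}, and order-preserving maps of a grid $\{1,\dots,N\}^n$, for which \citet{CGLRY26} prove the bound $(\log N)^{\Omega(\log n)}$. The last result is the closest to ours in form. \citet{ADFGSZ26} consider a relaxation of the contraction problem in which the norm is replaced by an unknown convex function.

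One obstacle to a lower bound in normed spaces is that contractions defined on a subset need not extend to the whole space. An adversary who merely keeps its answers pairwise consistent therefore proves nothing, and the map has to be constructed everywhere.

\textit{Contributions:}
First, in Theorem~\ref{thm:main} we prove that approximating the zero of a strongly monotone operator requires $n^{\Omega(\log n/\log\log n)}$ oracle calls when $\log\kappa=\bigO(n)$. Each call returns the operator, the norm and a subgradient of the norm, so it also provides a compatible weak pairing. The algorithm may be randomized and may compute freely between calls. To our knowledge, this is the first superpolynomial lower bound for unrestricted algorithms on contractions in a norm. It shows that the polynomial-time results above have no black-box extension to all norms.

Second, in Proposition~\ref{prop:amplify} we give the construction behind this bound. It places $m$ independent contractions in series and stores all of their states in $C\ll m$ copies of one state space. The logarithm of the condition number is tripled, up to an additive term, while the number of necessary evaluations is multiplied by $m$.

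Two ingredients are classical. Hiding random directions so that each query reveals at most one of them is a standard device in oracle complexity \citep{NY83,WS16}. Recovering a few components from a superposition along nearly orthogonal vectors is standard in sparse approximation \citep{T04}. The main work here is to combine them without any loss in the Lipschitz constant.

\section{Preliminaries}

\subsection{Notation}
All vector spaces are real and finite-dimensional, and logarithms are natural. We write $|\cdot|$ and $\langle\cdot,\cdot\rangle$ for the Euclidean norm and inner product. For $x\in\real$, let $x_+=\max\{x,0\}$ and $\clip(x)=\min\{x_+,1\}$. A compact set $V$ \emph{generates} the convex hull of $V\cup(-V)$. The least Lipschitz constant of a map $f$ is $\Lip(f)$, and $f$ is \emph{nonexpansive} if $\Lip(f)\le1$. A dot denotes a directional derivative.

\subsection{Contractions, Monotone Maps, and the Oracle}
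Let $\WP{\cdot}{\cdot}$ be a weak pairing compatible with a norm $\|\cdot\|$. Following \citet{DJPB24}, a map $\OF$ is \emph{strongly monotone} with parameter $c>0$ if
\[
-\WP{-(\OF(x)-\OF(y))}{x-y}\ge c\|x-y\|^2\qquad\text{for all }x,y.
\]
If $\Lip(\OT)\le1-\gamma$ with $\gamma\in{]0,1]}$, then $\OF=\Id-\OT$ is $2$-Lipschitz and strongly monotone with parameter $\gamma$. Its unique zero $x^*$ is the fixed point of $\OT$, and
\begin{equation}\label{eq:residual}
\|\OF(x)\|\ge\gamma\|x-x^*\|\qquad\text{for all }x.
\end{equation}

\begin{definition}[Oracle]
A \emph{query} at $x$ returns $\OF(x)$, $\|x\|$, and the subgradient $\varphi_x$ of $\|\cdot\|$ at $x$ that has least Euclidean length. An \emph{algorithm} chooses queries adaptively, possibly at random, and then outputs a point. Only queries are counted.
\end{definition}

The formula $\WP{v}{x}=\|x\|\varphi_x(v)$ defines a compatible weak pairing, so the algorithm can evaluate one.

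\subsection{Lipschitz Estimates}
\begin{lemma}[Two criteria for Lipschitz continuity]\label{lem:lip}
Let $f$ map a closed convex set $\mcD$ with nonempty interior into a normed space. Suppose the unit ball of the space containing $\mcD$ is generated by $V$. Each of the following implies $\Lip(f)\le\ell$.
\begin{enumerate}[(i)]
\item The map $f$ is Lipschitz and, for almost every $x$, $\|Df(x)v\|\le\ell$ for all $v\in V$.
\item The set $\mcD$ is covered by finitely many closed sets, on each of which $f$ is $\ell$-Lipschitz.
\end{enumerate}
\end{lemma}
\begin{proof}
In case (i), $Df(x)$ has operator norm at most $\ell$ almost everywhere. In case (ii), every point $y$ close enough to a given $x$ shares one of the closed sets with $x$, so $\|f(y)-f(x)\|\le\ell\|y-x\|$. The mean value inequality along segments completes the proof.
\end{proof}

We also use the following fact. If finitely many functions and their maximum are differentiable at an interior point, then the maximum has the same derivative there as each function that attains it.

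\section{Concealed Families of Contractions}

Fix an integer $m\ge3$. The next definition describes a random instance that can only be discovered one secret at a time.

\begin{definition}[Concealed family]\label{def:family}
Let $(W,\nu)$ be a fixed normed space. A \emph{concealed family} on it with parameters $(D,\gamma,S,\eps)$, where $D\ge1$ and $\gamma\in{]0,1]}$, consists of independent finite-valued random variables $\omega_1,\dots,\omega_S$, called \emph{secrets}. They determine a norm $\|\cdot\|$, a map $\OT:W\to W$, and symmetric convex bodies $B^0\subseteq\dots\subseteq B^S$. The body $B^t$ depends only on $\omega_1,\dots,\omega_t$, the body $B^0$ is the unit ball of $\nu$, and $B^S$ is the unit ball of $\|\cdot\|$. We require that, always,
\begin{itemize}
\item[(C1)] $\nu\le D\|\cdot\|$, $\Lip(\OT)\le1-\gamma$ w.r.t.\ $\|\cdot\|$, and the fixed point $x^*$ of $\OT$ satisfies $\|x^*\|\le m$.
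\end{itemize}
Moreover, for every $t<S$, every value of $\omega_1,\dots,\omega_t$, every point $x$ and every linear functional $\varphi$, each of the following must hold with conditional probability at least $1-\eps$:
\begin{itemize}
\item[(C2)] $\max_{B^S}\varphi=\max_{B^t}\varphi$;
\item[(C3)] $\OT(x)=y(\omega_{t+1})$, for a function $y$ that depends only on $x$ and $\omega_1,\dots,\omega_t$;
\item[(C4)] $\|x-x^*\|>1/2$.
\end{itemize}
\end{definition}

\begin{lemma}[Concealed families are hard]\label{lem:hard}
Consider a concealed family and let $\OF=\Id-\OT$.
\begin{enumerate}[(i)]
\item Given $t<S$, $\omega_1,\dots,\omega_t$ and $x$, with probability at least $1-\eps$ the pair $(\|x\|,\varphi_x)$ equals the corresponding pair for the norm $\|\cdot\|_t$ with unit ball $B^t$.
\item An algorithm that makes at most $t<S$ queries outputs a point within distance $1/2$ of $x^*$ with probability at most $(2t+1)\eps$.
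\end{enumerate}
\end{lemma}
\begin{proof}
Regarding (i), let $\varphi$ be the shortest subgradient of $\|\cdot\|_t$ at $x$. If (C2) holds for $\varphi$, then $\|x\|\ge\varphi(x)=\|x\|_t\ge\|x\|$. The subdifferential of $\|\cdot\|$ at $x$ is then contained in that of $\|\cdot\|_t$, and it contains $\varphi$. Hence $\varphi_x=\varphi$.

Regarding (ii), fix the random choices of the algorithm. By (i), (C3) and induction on $i\le t$, the first $i$ answers agree with a function of $\omega_1,\dots,\omega_i$ outside an event of probability $2i\eps$. The output therefore agrees with a function of $\omega_1,\dots,\omega_t$ outside an event of probability $2t\eps$. Apply (C4) to the value of this function.
\end{proof}

\begin{proposition}[Amplification]\label{prop:amplify}
Suppose $(W,\nu)$ carries a concealed family with parameters $(D,\gamma,S,\eps)$. Let $0<\eta\le1/(1000D)$, let $K$ be a positive integer, and set $C=\lceil4\eta^{-12}\log(mK)\rceil$. Then some space of dimension $C(\dim W+2m)$ carries a concealed family with parameters
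\[
\big(D+20,\quad \gamma^3\eta^{15m},\quad m(S+2),\quad m\eps+3m^3/K\big).
\]
\end{proposition}

\section{Placing Contractions in Series}\label{sec:construction}

This section proves Proposition~\ref{prop:amplify}. The new instance consists of $m$ \emph{cells}, numbered $0,\dots,m-1$. Cell $a$ has an entry key $p_a$, an independent copy of the given family, and an exit key $q_a$. The new fixed point is $\sum_a(p_a+q_a)$. Moving along $p_a$ switches on the inner contraction of cell $a$. Approaching the inner fixed point reveals $q_a$. Moving along $q_a$ then erases the inner state and reveals $p_{a+1}$.

Two features make this possible with Lipschitz constant less than one. First, $p_a$ lies in a flat face of the unit sphere that extends in all inner directions of cell $a$. This face absorbs the effect of switching the cell on. Second, a finished cell occupies no shared storage, so the inner states can be stored along nearly orthogonal vectors. The resulting interference is removed exactly in the directions where the Lipschitz bound is tight.

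Throughout, we use the constants
\[
\zeta=\eta^5,\qquad \mu=\eta^6,\qquad \alpha=\frac{\zeta\gamma^2}{200m},\qquad \tau=\frac{\gamma\alpha}{40},\qquad r=1-\zeta-\frac\gamma8 .
\]

\subsection{The Space and the Norm}\label{sec:norm}

For $p$ uniform in $\{\pm C^{-1/2}\}^C$ and fixed $y\in\real^C$, Hoeffding's inequality gives
\begin{equation}\label{eq:hoeffding}
\Pr\big[\,|\langle p,y\rangle|>\mu|y|\,\big]\le2e^{-C\mu^2/2}\le2(mK)^{-2}\le1/K .
\end{equation}
By a union bound, there are $mK$ such vectors whose pairwise inner products are at most $\mu$ in absolute value. Fix them and split them into sets $\mcG_0,\dots,\mcG_{m-1}$ of size $K$. Let $\mcG$ consist of these vectors and the standard basis. Since $C^{-1/2}\le\mu$, distinct $g,g'\in\mcG$ satisfy $|\langle g,g'\rangle|\le\mu$.

The shared storage is $E=W\otimes\real^C$, with the norm
\[
\nu_E(e)=\min\Big\{\sum_{g\in\mcG}\nu(w_g)\;\Big|\;e=\sum_{g\in\mcG}w_g\otimes g\Big\}.
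\]
For $g\in\mcG$, define the linear map $\Pi_g:E\to W$ by $\Pi_g(w\otimes g')=\langle g,g'\rangle w$. Then $\nu(\Pi_ge)\le\nu_E(e)$ and $\nu_E(w\otimes g)=\nu(w)$. The new space and its fixed norm are
\[
X=E\oplus\bigoplus_{a=0}^{m-1}(U_a\oplus U_a'),\qquad
\nu_X(x)=\nu_E(e)+10\sum_a\big(|y_a|+|y_a'|\big).
\]
Here $U_a$ and $U_a'$ are copies of $\real^C$, and $e,y_a,y_a'$ are the components of $x$.

The secrets are listed cell by cell. Those of cell $a$ are, in order:
\begin{enumerate}[(1)]
\item the pair $(p_a,g_a)$, with $p_a\in U_a$ uniform in $\{\pm C^{-1/2}\}^C$ and $g_a$ independent and uniform in $\mcG_a$;
\item the $S$ secrets of a copy of the given family, with norm $N_a$, map $\OT_a$ and fixed point $x_a^*$;
\item the vector $q_a\in U_a'$, uniform in $\{\pm C^{-1/2}\}^C$.
\end{enumerate}
Set $z_a=\alpha x_a^*$. Then
\begin{equation}\label{eq:small}
N_a\le\nu\le DN_a,\qquad N_a(z_a)\le\zeta\gamma/200 .
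\end{equation}

The model of cell $a$ is the space $Z_a=\real\times\real\times W$ of triples $\xi=(P,H,d)$, with the norm
\[
\|\xi\|_a=\max\big\{|P|,\ \zeta|P|+|H|+N_a(d)\big\}.
\]
Here $P$ measures how far the cell is switched on, $H$ measures progress along the exit key, and $d$ is the inner error. We embed $Z_a$ in $X$ by
\begin{equation}\label{eq:J}
J_a\xi=s\,p_a+\lambda\,q_a+w\otimes g_a,\qquad\text{where}\quad s=P,\quad\lambda=\frac{H}{1-\zeta},\quad w=d+(s-\lambda)z_a .
\end{equation}
The unit ball of $Z_a$ is generated by the \emph{corner} $\xi^\star=(1,1-\zeta,0)$, for which $J_a\xi^\star=p_a+q_a$, and by the \emph{ordinary generators}
\begin{equation}\label{eq:ordinary}
(1,-(1-\zeta),0),\qquad(0,1,0),\qquad(1,0,(1-\zeta)v),\qquad(0,0,v),\qquad N_a(v)\le1 .
\end{equation}
In the coordinates of \eqref{eq:J}, every ordinary generator satisfies
\begin{equation}\label{eq:slack}
|s|\le1,\qquad|s+\lambda|/2\le0.6,\qquad|s-\lambda|\le2,\qquad N_a(w)\le1 .
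\end{equation}

The new norm $\|\cdot\|$ on $X$ has the unit ball $B$ generated by the unit ball of $\nu_X$ and, for each $a$, by
\begin{itemize}
\item[(B1)] $w\otimes g_a$ and $p_a+r\,w\otimes g_a$ with $N_a(w)\le1$, and $p_a+y$ with $y\in U_a'$ and $|y|\le1/20$;
\item[(B2)] $p_a+q_a$, \ $p_a-q_a+2z_a\otimes g_a$, \ and \ $(q_a-z_a\otimes g_a)/(1-\zeta)$.
\end{itemize}
The vectors in (B2) are $J_a(1,\pm(1-\zeta),0)$ and $J_a(0,1,0)$. Every generator of $B$ has $\nu_X$-norm at most $D+20$, so $\nu_X\le(D+20)\|\cdot\|$.

\begin{lemma}[Embedding of a cell]\label{lem:embed}
Let $\xi=(P,H,d)$ satisfy $\|\xi\|_a\le1$. If $d=0$, or if $\zeta|P|+|H|+N_a(d)\le1-\gamma/4$, then $J_a\xi\in B$.
\end{lemma}
\begin{proof}
The section $d=0$ of the unit ball of $Z_a$ is a hexagon whose vertices are mapped to the vectors (B2) and their negatives. In the second case it suffices to consider extreme points of the set of admissible $\xi$. Each has either $d=0$, or $H=0$ and $P\in\{0,\pm1\}$. We have $J_a(0,0,d)=d\otimes g_a\in B$. Finally, $J_a(1,0,d)=p_a+(d+z_a)\otimes g_a$, and $N_a(d+z_a)\le1-\zeta-\gamma/4+N_a(z_a)\le r$.
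\end{proof}

\subsection{Nonexpansive Coordinates for the Cells}

We first read off the coefficients of the keys. For a unit vector $p$, let
\[
h_p(y)=\clip\big(\langle p,y\rangle-2\,|y-\langle p,y\rangle p|\big).
\]
This function is $3$-Lipschitz, its derivative along $p$ lies in $[0,1]$, and it vanishes when $|\langle p,y\rangle|\le\mu|y|$. Define
\[
\Read(x)=\big(e,(s_a,\lambda_a)_{a}\big)\in\mcD:=E\times[0,1]^{2m},\qquad s_a=h_{p_a}(y_a),\quad\lambda_a=h_{q_a}(y_a').
\]
For $\xi\in Z_a$, let $\bar J_a\xi\in E\times\real^{2m}$ have $e=w\otimes g_a$, $s_a=s$ and $\lambda_a=\lambda$ as in \eqref{eq:J}, and all other coordinates zero. Give $E\times\real^{2m}$ the norm whose unit ball is generated by the vectors $\bar J_a\xi$ with $\|\xi\|_a\le1$, and by the vectors $w\otimes g$ with $\nu(w)\le1$ and $g\in\mcG\setminus\{g_0,\dots,g_{m-1}\}$. We call the latter \emph{unused generators}.

\begin{lemma}[Reading the keys]\label{lem:read}
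The map $\Read:(X,\|\cdot\|)\to\mcD$ is nonexpansive.
\end{lemma}
\begin{proof}
We apply Lemma~\ref{lem:lip}(i). The derivative along $J_a\xi$ is $\bar J_a\xi'$, where, for some $\theta,\theta'\in[0,1]$,
\[
\xi'=\big(\theta P,\ \theta'H,\ d+((1-\theta)P-(1-\theta')\lambda)z_a\big).
\]
Since $N_a(z_a)\le\zeta$, we have $\|\xi'\|_a\le\|\xi\|_a$. This covers (B2), as well as $w\otimes g_a=J_a(0,0,w)$ and $p_a+rw\otimes g_a=J_a(1,0,rw-z_a)$. Unused generators are mapped to themselves. The remaining generators are $p_a+y$ and the vectors of length at most $1/10$ in $U_a$ or $U_a'$. Along these, $\dot e=0$, $|\dot s_a|\le1$ and $|\dot\lambda_a|\le0.3$, which gives a vector of norm at most $1$.
\end{proof}

All functions in the rest of this subsection are defined on $\mcD$. Put
\[
u_a=(s_a+\lambda_a)/2\in[0,1],\qquad\sigma_a=s_a-\lambda_a,\qquad\Pi_a=\Pi_{g_a},\qquad\mu_{lj}=\langle g_l,g_j\rangle .
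\]
For $l\ne j$ there is a unique decomposition, linear in $e$,
\begin{equation}\label{eq:pair}
e=w_{l|j}\otimes g_l+w_{j|l}\otimes g_j+e_{lj},\qquad\Pi_le_{lj}=\Pi_je_{lj}=0 .
\end{equation}
Explicitly, $w_{l|j}=(\Pi_le-\mu_{lj}\Pi_je)/(1-\mu_{lj}^2)$. If $e=w\otimes g$ with $g\in\mcG\setminus\{g_l\}$, then $\nu(w_{l|j})\le2\mu\,\nu(w)$. Consequently, every $e$ satisfies $\nu(w_{l|j})\le\nu_E(e)$ and $\nu_E(e_{lj})\le2\nu_E(e)$. Define
\[
M_{j|l}=\nu(w_{j|l})+|\sigma_j|,\qquad R_{lj}=\nu_E(e_{lj})+\sum_{a\ne l,j}|\sigma_a| .
\]
Thus $M_{j|l}$ measures the unfinished part of cell $j$, and $R_{lj}$ measures everything unfinished outside cells $l$ and $j$. For $l<j$, define
\begin{align*}
\beta_{l|j}&=(\tfrac12-\zeta)\sigma_l+N_l(w_{l|j}-\sigma_lz_l),\\
\Delta_{lj}&=\max\Big\{0,\ \max_{i>j}\big(\nu(\Pi_ie_{lj})+|\sigma_i|-\tfrac12R_{lj}\big)\Big\},\\
\theta_{lj}&=\clip\big(2-10R_{lj}/M_{j|l}\big),\qquad\text{with }\theta_{lj}=0\text{ if }M_{j|l}=0 .
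\end{align*}
Maxima over empty index sets are omitted. The functions $R_{lj}$ and $\Delta_{lj}$ are constant along $\bar J_lZ_l$ and along $\bar J_jZ_j$. For each $l$, let
\begin{align}
\hat w_l&=\Pi_le-\sum_{j>l}\theta_{lj}\,\mu_{lj}\,w_{j|l},\nonumber\\
L_l&=\max\Big\{0,\ \max_{i<l}\big(\beta_{i|l}-\eta\Delta_{il}+3\eta^2R_{il}\big)\Big\},\label{eq:L}\\
A_l&=\max\Big\{0,\ \max_{j>l}\big(\tfrac12\sigma_j+\eta\Delta_{lj}-2\eta^2R_{lj}\big),\ \max_{j>l}\big(\tfrac{1-\eta^4}2\sigma_j+\eta\Delta_{lj}-\eta^2R_{lj}\big)\Big\}.\label{eq:A}
\end{align}
We call the two terms with index $j$ in \eqref{eq:A} the \emph{tight} and the \emph{relaxed} term, respectively. The coordinates of cell $l$ are $\xi_l=(P_l,H_l,d_l)\in Z_l$, where
\begin{equation}\label{eq:xi}
P_l=s_l-\sum_{a<l}(1-u_a)-L_l,\qquad
H_l=(1-\zeta)\lambda_l+\sum_{a>l}u_a+A_l,\qquad
d_l=\hat w_l-(P_l-\lambda_l)z_l .
\end{equation}
Unfinished work in earlier cells lowers $P_l$, and progress in later cells raises $H_l$. Note that $P_l\le1$ and $H_l\ge0$.

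\begin{lemma}[Estimates for a pair of cells]\label{lem:pair}
Let $l<j$, $R=R_{lj}$ and $M=M_{j|l}$. Then
\begin{enumerate}[(i)]
\item $M_{i|l}\le R+2\mu M$ for $i\notin\{l,j\}$, and at most one of the numbers $\theta_{li}$, $i>l$, is nonzero;
\item $\hat w_l=w_{l|j}$ if $R<M/10$, and always $\nu(\hat w_l-w_{l|j})\le20\mu R$;
\item $L_l\le(2R-\eta M/4)_+$.
\end{enumerate}
\end{lemma}
\begin{proof}
Regarding (i), apply the linear map $e\mapsto w_{i|l}$ to \eqref{eq:pair}. This gives $\nu(w_{i|l})\le2\mu\,\nu(w_{j|l})+\nu_E(e_{lj})$, and the inequality follows. If $\theta_{lj}>0$, then $R<M/5$, so $M_{j|l}$ is strictly larger than every other $M_{i|l}$. At most one index has this property.

Regarding (ii), note that $\Pi_le=w_{l|j}+\mu_{lj}w_{j|l}$. If $R<M/10$, then $\theta_{lj}=1$ and (i) gives $\hat w_l=w_{l|j}$. Otherwise, $M$ and all $M_{i|l}$ are at most $10R$, so $\nu(\hat w_l-w_{l|j})\le\mu M+\mu\max_iM_{i|l}\le20\mu R$.

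Regarding (iii), let $i<l$. Applying $e\mapsto e_{il}$ to \eqref{eq:pair} gives $e_{il}=w_{j|l}\otimes g_j+e'$ with $\nu_E(e')\le4\mu M+2\nu_E(e_{lj})$. Hence
\[
R_{il}\le(1+4\mu)M+2R,\qquad\nu(\Pi_je_{il})+|\sigma_j|\ge(1-4\mu)M-2R,
\]
and so $\Delta_{il}\ge(\frac12-6\mu)M-3R$. Also $\beta_{i|l}\le M_{i|l}\le R+2\mu M$ by \eqref{eq:small}. Since $\eta\le10^{-3}$, the term with index $i$ in \eqref{eq:L} is at most $2R-\eta M/4$.
\end{proof}

\begin{lemma}[Nonexpansiveness of the coordinates]\label{lem:coords}
Each map $\xi_l:\mcD\to Z_l$ is nonexpansive.
\end{lemma}
\begin{proof}
Where $M_{j|l}>0$, we have $M_{j|l}|\dot\theta_{lj}|\le10|\dot R_{lj}|+2|\dot M_{j|l}|$. Since $\nu(w_{j|l})\le M_{j|l}$, the product $\theta_{lj}w_{j|l}$ is Lipschitz, and hence so is $\xi_l$. We apply Lemma~\ref{lem:lip}(i) at an interior point where all the functions above are differentiable and all $\sigma_a$ are nonzero.

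Along $\bar J_l\xi$, the functions $L_l$, $A_l$, $\theta_{lj}$ and $w_{j|l}$ are constant. Hence $\dot\xi_l=\xi$.

Along $\bar J_a\xi^\star$ with $a\ne l$, the vector $e$ and all $\sigma_i$ are constant, and $\dot u_a=1$. Hence $\dot\xi_l=(1,0,-z_l)$ if $a<l$, and $\dot\xi_l=(0,1,0)$ if $a>l$. Both vectors have norm $1$.

It remains to consider an unused generator, or $\bar J_a\xi$ with $a\ne l$ and $\xi$ an ordinary generator. By \eqref{eq:small} and \eqref{eq:slack}, $\nu_E(\dot e)\le D$ and $\sum_i|\dot\sigma_i|\le2$. For all indices, therefore, $|\dot M|\le3D$, $|\dot R|\le6D$ and $|\dot\Delta|\le9D$. In each term of \eqref{eq:L} and \eqref{eq:A}, the part involving $\Delta$ and $R$ thus has derivative at most $10D\eta\le0.01$ in absolute value. By Lemma~\ref{lem:pair}(i), the derivative of $\hat w_l$ has $\nu$-norm at most $\mu(D+D+66D)\le\zeta$.

We claim that $|\dot P_l|\le1$. Suppose first that the generator belongs to a cell $a<l$ and that the term with index $a$ attains $L_l$. Then $R_{al}$ and $\Delta_{al}$ are constant, so $\dot P_l$ is the derivative of
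\begin{equation}\label{eq:ubeta}
u_a-\beta_{a|l}=\zeta s_a+(1-\zeta)\lambda_a-N_a(w_{a|l}-\sigma_az_a).
\end{equation}
This derivative is at most $\|\xi\|_a\le1$ in absolute value. In all other cases, $|\dot P_l|\le0.6+2\mu D+0.01\le1$ by \eqref{eq:slack}.

By the claim, $\zeta|\dot P_l|+N_l(\dot d_l)\le3\zeta$. It therefore suffices to show either that $|\dot H_l|\le1-3\zeta$, or that $|\dot H_l|\le1$ and $\dot P_l$, $\dot d_l$ both vanish. We have $|\dot H_l|\le0.61$ unless the generator belongs to a cell $a>l$ and a term with index $a$ attains $A_l$. In that case $R_{la}$ and $\Delta_{la}$ are constant, and there are two possibilities.

If the relaxed term attains $A_l$, then $\dot H_l=(1-\eta^4)\dot s_a+\eta^4\dot u_a$. By \eqref{eq:slack}, $|\dot H_l|\le1-0.4\eta^4\le1-3\zeta$.

If the tight term attains $A_l$, then $|\dot H_l|=|\dot s_a|\le1$. Comparing the tight term with the relaxed term gives $R_{la}\le\eta^2\sigma_a/2$. Since $\sigma_a\neq0$, we have $R_{la}<\eta M_{a|l}/8$ on a neighborhood of the point. There, $L_l=0$ and $\hat w_l=w_{l|a}$ by Lemma~\ref{lem:pair}. As $w_{l|a}$ is constant along $\bar J_aZ_a$, both $\dot P_l$ and $\dot d_l$ vanish.
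\end{proof}

For $\xi=(P,H,d)\in Z_l$, let $Q(\xi)=\zeta P+H-N_l(d)$. This function is nonexpansive on $Z_l$. Write $Q_l=Q(\xi_l)$. We picture cell $l$ as occupying the interval $[l,l+1]$, with $P_l$ and $Q_l$ as two measures of progress through it. The next lemma shows that a cell is entered only after all earlier cells have been left.

\begin{lemma}[Ordering of the cells]\label{lem:order}
If $l<j$, then $j+P_j\le l+Q_l$ on $\mcD$.
\end{lemma}
\begin{proof}
Write $R=R_{lj}$ and $V=\sum_{a<j}u_a+s_j-\beta_{l|j}+\eta\Delta_{lj}$. The term with index $l$ in $L_j$ gives
\[
j+P_j\le V-3\eta^2R .
\]
By \eqref{eq:small} and Lemma~\ref{lem:pair}(ii),
\[
N_l(d_l)\le N_l(w_{l|j}-\sigma_lz_l)+20\mu R+\zeta(s_l-P_l).
\]
Together with the identity \eqref{eq:ubeta} for the pair $(l,j)$, this yields
\[
Q_l\ge\sum_{a\ge l}u_a-\beta_{l|j}+A_l-2\zeta(s_l-P_l)-20\mu R .
\]
Since $u_a\le1$ and $L_l\le2R$, we have $l-2\zeta(s_l-P_l)\ge\sum_{a<l}u_a-4\zeta R$. Now bound $A_l$ from below by its tight term with index $j$, use $u_j+\sigma_j/2=s_j$, and drop the nonnegative numbers $u_a$ with $a>j$. We obtain
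\[
l+Q_l\ge V-(2\eta^2+4\zeta+20\mu)R\ge V-3\eta^2R .\qedhere
\]
\end{proof}

\subsection{The Contraction}

We first modify $\OT_j$ so that it can be switched on gradually. Let
\[
\chi_j(v)=\clip\Big(1+\frac\gamma2-\frac{\gamma}{2m}N_j(v)\Big)\,v,\qquad\OS_j(v)=\alpha\,\OT_j\big(\chi_j(v/\alpha)\big).
\]
The map $\chi_j$ is the identity where $N_j(v)\le m$ and vanishes where $N_j(v)\ge3m/\gamma$. By the product rule, $\Lip(\chi_j)\le1+\gamma/2$. Hence $\OS_j$ fixes $z_j$, satisfies $\Lip(\OS_j)\le1-\gamma/2$, and is constant where $N_j(v-z_j)\ge4\alpha m/\gamma$. Define
\[
\Phi_j(P,d)=P\big(\OS_j(z_j+d/P)-z_j\big)\quad\text{for }P>0,\qquad\Phi_j(0,d)=0 .
\]
This map is continuous because $\OS_j$ is bounded. With $v=z_j+d/P$, its partial derivative in $P$ is $\OS_j(v)-z_j-D\OS_j(v)(v-z_j)$, which has norm at most $8\alpha m/\gamma\le\gamma/25$. Thus
\begin{equation}\label{eq:Phi}
N_j\big(\Phi_j(P,d)-\Phi_j(P',d')\big)\le(1-\gamma/2)\,N_j(d-d')+(\gamma/25)\,|P-P'| .
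\end{equation}

For $\xi=(P,H,d)\in Z_j$ with $0\le P\le1$ and $H\ge0$, set
\begin{align*}
d^\circ&=\big(1-H/N_j(d)\big)_+\,d,&H^\circ&=\min\big\{(H-N_j(d))_+,\ (1-\zeta)P\big\},\\
d^+&=\Phi_j(P,d^\circ),&H^+&=(1-\tau)H^\circ+\tau\big((1-\zeta)P-2N_j(d^\circ)/\alpha\big)_+,
\end{align*}
with $d^\circ=0$ if $d=0$. The first line cancels $H$ against the inner error. The second line applies the inner contraction and, if the error is small, moves along the exit key. With $\pi_j=\tau(\zeta/8)^j$, define
\begin{equation}\label{eq:G}
\OG_j(\xi)=\sum_{a<j}(p_a+q_a)+J_j(P,H^+,d^+)+\pi_j(1-P)\,p_j+\pi_{j+1}\big(2\min\{P,Q(\xi)\}-1\big)_+\,p_{j+1}.
\end{equation}
The last term is omitted for $j=m-1$. For $P<0$, set $\OG_j(P,H,d)=\OG_j(0,H,d)$.

\begin{lemma}[The map of one cell]\label{lem:cell}
The map $\OG_j$ from $\{P\le1,\ H\ge0\}\subseteq Z_j$ to $(X,\|\cdot\|)$ has the following properties.
\begin{enumerate}[(i)]
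\item $\OG_j(\xi)=\OG_j(0)$ if $P\le0$, and $\OG_j(\xi)=\OG_j(P\xi^\star)$ if $0\le P\le Q(\xi)$.
\item $\OG_j(\xi^\star)=\OG_{j+1}(0)$ for $j<m-1$, and $\OG_{m-1}(\xi^\star)=\sum_a(p_a+q_a)$.
\item $\Lip(\OG_j)\le1-\zeta\pi_j/2$.
\end{enumerate}
\end{lemma}
\begin{proof}
If $P=0$, then $H^+=0$ and $d^+=0$. If $0\le P\le Q(\xi)$, then $d^+=0$ and $H^+=(1-\zeta)P$. Statements (i) and (ii) follow from \eqref{eq:G}.

Regarding (iii), the map is Lipschitz, and it suffices to bound its derivative where $P>0$ and $H\ne N_j(d)$. Take a direction $(\dot P,\dot H,\dot d)$ of norm at most $1$ and put $b=|\dot P|$. Then $b\le1$ and $|\dot H|+N_j(\dot d)\le1-\zeta b$. Since $p_j=J_j(1,0,0)-z_j\otimes g_j$, the derivative of the two middle terms of \eqref{eq:G} is
\[
J_j\xi'+\pi_j\dot P\,z_j\otimes g_j,\qquad\text{where }\xi'=\big((1-\pi_j)\dot P,\ \dot H^+,\ \dot d^+\big).
\]
The second summand has norm at most $\zeta\pi_j/4$ by \eqref{eq:small}. The last term of \eqref{eq:G} contributes at most $2\pi_{j+1}=\zeta\pi_j/4$. It remains to show that $\|J_j\xi'\|\le1-\zeta\pi_j$.

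Suppose $H<N$, where $N=N_j(d)$. Then $H^\circ=0$ nearby, and
\[
\dot d^\circ=\Big(1-\frac HN\Big)\dot d+\Big(\frac HN\dot N-\dot H\Big)\frac dN,\qquad\text{so}\qquad N_j(\dot d^\circ)\le N_j(\dot d)+|\dot H|\le1-\zeta b .
\]
By \eqref{eq:Phi} and $2\tau/\alpha=\gamma/20$,
\[
\zeta b+|\dot H^+|+N_j(\dot d^+)\le\zeta b+\Big(1-\frac\gamma2+\frac\gamma{20}\Big)(1-\zeta b)+\frac\gamma{25}+\tau\le1-\frac\gamma3 .
\]
As $\zeta\pi_j\le\gamma/12$, the second case of Lemma~\ref{lem:embed} applies to $\xi'/(1-\zeta\pi_j)$.

Suppose instead $H>N_j(d)$. Then $d^\circ=d^+=0$ nearby, and $|\dot H^\circ|\le1-\zeta b$. Hence
\[
\zeta(1-\pi_j)b+|\dot H^+|\le\zeta(1-\pi_j)b+(1-\tau)(1-\zeta b)+\tau(1-\zeta)b=1-\zeta\pi_jb-\tau(1-b).
\]
Since $\pi_j\le\tau$, we get $\|\xi'\|_j\le1-\zeta\pi_j$, and the first case of Lemma~\ref{lem:embed} applies.
\end{proof}

From now on, regard $\xi_l$, $P_l$ and $Q_l$ as functions on $X$ by composing them with $\Read$. They are nonexpansive by Lemmas~\ref{lem:read} and~\ref{lem:coords}. So are
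\[
\Psi_j=\min_{l\le j}\,(l+Q_l)\qquad\text{and}\qquad\psi_j=\clip(\Psi_j-j).
\]
The closed sets $\Omega_j=\{\Psi_{j-1}\ge j\}\cap\{\Psi_j\le j+1\}$ cover $X$. Here the first condition is omitted for $j=0$ and the second for $j=m-1$. For $x\in\Omega_j$, define
\begin{equation}\label{eq:T}
\OT(x)=\begin{cases}\OG_j(\xi_j)&\text{if }P_j\ge\psi_j,\\ \OG_j(\psi_j\xi^\star)&\text{if }P_j\le\psi_j .\end{cases}
\end{equation}

\begin{lemma}[Contractivity]\label{lem:contraction}
The map $\OT$ is well defined, $\Lip(\OT)\le1-\gamma^3\eta^{15m}$, and its fixed point is $x^*=\sum_a(p_a+q_a)$.
\end{lemma}
\begin{proof}
If $P_j=\psi_j$, then either $P_j=0$ or $0<P_j\le\Psi_j-j\le Q_j$. In both cases the two lines of \eqref{eq:T} agree by Lemma~\ref{lem:cell}(i).

Next, let $x\in\Omega_j\cap\Omega_{j'}$ with $j<j'$. Then $j'\le\Psi_{j'-1}\le\Psi_j\le j+1$, so $j'=j+1=\Psi_j$. Thus $\psi_j=1\ge P_j$, and the rule for $\Omega_j$ gives $\OG_j(\xi^\star)$. Moreover, $\psi_{j+1}=0$, and Lemma~\ref{lem:order} gives $P_{j+1}\le\Psi_j-(j+1)=0$. The rule for $\Omega_{j+1}$ therefore gives $\OG_{j+1}(0)$. These values agree by Lemma~\ref{lem:cell}(ii).

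Since $\|\xi^\star\|_j=1$, Lemmas~\ref{lem:lip}(ii) and~\ref{lem:cell}(iii) give $\Lip(\OT)\le1-\zeta\pi_{m-1}/2$. Here
\[
\frac{\zeta\pi_{m-1}}2\ge\frac{\gamma^3\zeta}{8000m}\Big(\frac\zeta8\Big)^m\ge\gamma^3\zeta^{3m}=\gamma^3\eta^{15m}.
\]
At $x^*$ we have $e=0$ and $s_a=\lambda_a=1$ for all $a$. Hence $L_l=A_l=0$ and $l+Q_l=m$ for all $l$. It follows that $\OT(x^*)=\OG_{m-1}(\xi^\star)=x^*$.
\end{proof}

By (B2), $\|x^*\|\le m$. This establishes (C1).

\subsection{Concealment}

Call the first $t$ secrets \emph{revealed}. Let $B^t$ be generated by the following vectors:
\begin{itemize}
\item the unit ball of $\nu_X$;
\item the vectors (B1) of each cell $a$ for which $(p_a,g_a)$ is revealed, with the unit ball of $N_a$ replaced by the body of the inner family that corresponds to its revealed secrets;
\item the vectors (B2) of each cell $a$ for which $q_a$ is revealed.
\end{itemize}
These bodies increase from the unit ball of $\nu_X$ to $B$. For the rest of this subsection, fix $t<m(S+2)$ and the revealed secrets. Let $j$ be the cell that contains the next secret.

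\begin{lemma}[Concealment of the norm]\label{lem:hidenorm}
Property \emph{(C2)} holds with probability at least $1-m\eps-2m/K$.
\end{lemma}
\begin{proof}
We may assume $\max_{B^t}\varphi=1$. Let $\varphi_a\in U_a$ and $\varphi_a'\in U_a'$ represent the restrictions of $\varphi$, so that $|\varphi_a|,|\varphi_a'|\le10$. Outside an event of probability $m\eps+2m/K$, the following hold.
\begin{itemize}
\item Every unrevealed key satisfies $|\varphi(p_a)|\le\mu|\varphi_a|$ or $|\varphi(q_a)|\le\mu|\varphi_a'|$, as applicable. This follows from \eqref{eq:hoeffding}.
\item For every $a$, the functional $w\mapsto\varphi(w\otimes g_a)$ has the same maximum on the unit ball of $N_a$ as on the currently revealed body of that inner family. This follows from (C2) for the inner family, conditionally on $g_a$.
\end{itemize}
We show that $|\varphi|\le1$ on all generators of $B$.

Consider (B1). If $(p_a,g_a)$ is revealed, the bound follows from the second item. Otherwise, the revealed inner body is the unit ball of $\nu$, so $|\varphi(w\otimes g_a)|\le1$ whenever $N_a(w)\le1$. The other vectors in (B1) give at most $10\mu+r\le1$ and $10\mu+1/2\le1$.

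Consider (B2) for a cell whose key $q_a$ is unrevealed, and put $\delta=1-|\varphi(p_a)|\ge0$. The bounds on (B1) imply $|\varphi_a'|\le20\delta$ and $|\varphi(w\otimes g_a)|\le N_a(w)\delta/r$. Hence $|\varphi(q_a)|\le20\mu\delta$ and $|\varphi(z_a\otimes g_a)|\le\zeta\delta$. These estimates give $|\varphi|\le1$ on all three vectors in (B2).
\end{proof}

\begin{lemma}[Concealment of the map]\label{lem:hidemap}
Property \emph{(C3)} holds with probability at least $1-3\eps-3m^3/K$.
\end{lemma}
\begin{proof}
Fix $x$. We first exclude two events. By \eqref{eq:hoeffding}, outside an event of probability $2m/K$, the coefficient $s_a$ or $\lambda_a$ of every unrevealed key is zero. In particular, $\lambda_j=0$ and $u_i=\sigma_i=0$ for $i>j$.

Say that $g\in\mcG$ is \emph{heavy} for $e'\in E$ if $\nu(\Pi_ge')>\nu_E(e')/2$. For three distinct vectors $g$, the numbers $\nu(\Pi_ge')$ sum to at most $(1+2\mu)\nu_E(e')$. Thus at most two vectors are heavy for a given $e'$. For $i>j$, consider the vectors $e_{ll'}$ with $l<l'<i$ and the vectors $e_l:=e-\Pi_le\otimes g_l$ with $l<i$. There are at most $m^2$ of them, and they are independent of $g_i$. Outside an event of probability $2m^3/K$, therefore, no $g_i$ with $i>j$ is heavy for any of its vectors.

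Assume neither event occurs, and let $i>j$. Then cell $i$ can be deleted from the definitions of $\xi_0,\dots,\xi_j$, for the following reasons.
\begin{itemize}
\item The term with index $i$ in every $\Delta_{ll'}$ is nonpositive. In particular, $\Delta_{ll'}=0$ whenever $l'\ge j$.
\item Both terms with index $i$ in $A_l$ are nonpositive, since $\sigma_i=\Delta_{li}=0$.
\item We have $\theta_{li}=0$. Otherwise $\nu_E(e_{li})<\nu(w_{i|l})/5$. Since $e_l=w_{i|l}\otimes(g_i-\mu_{li}g_l)+e_{li}$ and $\Pi_ie_l=(1-\mu_{li}^2)w_{i|l}$, the vector $g_i$ would be heavy for $e_l$.
\end{itemize}
Consequently $H_j=0$. Moreover, $\xi_0,\dots,\xi_{j-1}$, $P_j$ and $\hat w_j$ agree with expressions that involve only $x$, the secrets of cells $0,\dots,j-1$, and $(p_j,g_j)$. In what follows we use these expressions.

If $j>0$ and $\Psi_{j-1}<j$, then $x\in\Omega_l$ for some $l<j$, and the same data determine $\OT(x)$. Otherwise $x\in\Omega_j$, because $Q_j\le\zeta P_j\le\zeta$. If $P_j\le0$, then $\psi_j=0$, and $\OT(x)=\OG_j(0)$ is again determined by these data. This settles the case in which the next secret is $(p_j,g_j)$, since then $P_j\le s_j=0$.

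Now suppose $P_j>0$, with $(p_j,g_j)$ revealed. Then $\psi_j\le P_j$, so $\OT(x)=\OG_j(\xi_j)$. The last term of \eqref{eq:G} vanishes because $Q_j<1/2$. If the next secret is $q_j$, then $\OT(x)$ is determined by the first $t+1$ secrets.

Finally, suppose the next secret belongs to the inner family of cell $j$. The point $v=\hat w_j/(\alpha P_j)$ is determined by $x$ and the revealed secrets. Since $H_j=0$, we have $d^\circ=d_j=\alpha P_j(v-x_j^*)$. By (C4) for the inner family, $2N_j(d^\circ)/\alpha>P_j$ except with probability $\eps$. In that case $H^+=0$ and
\[
\OT(x)=\sum_{a<j}(p_a+q_a)+\big(P_j+\pi_j(1-P_j)\big)p_j+\alpha P_j\,\OT_j(\chi_j(v))\otimes g_j .
\]
By Lemma~\ref{lem:hard}(i), $N_j(v)$, and hence $\chi_j(v)$, agrees with a function of the revealed secrets except with probability $\eps$. Property (C3) for the inner family, applied at the resulting point, completes the proof.
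\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:amplify}]
The space $X$ has the stated dimension, and there are $m(S+2)$ secrets. Property (C1) was proved above. Since $m\ge3$, Lemmas~\ref{lem:hidenorm} and~\ref{lem:hidemap} give (C2) and (C3). By Lemma~\ref{lem:read}, the function $\lambda_{m-1}$ on $X$ has Lipschitz constant at most $1/(1-\zeta)$, and it equals $1$ at $x^*$. Thus $\|x-x^*\|\le1/2$ implies $\lambda_{m-1}(x)>0$. The key $q_{m-1}$ is the last secret, so this event has probability at most $1/K$ by \eqref{eq:hoeffding}. This proves (C4).
\end{proof}

\section{The Complexity of Finding Zeros}

\begin{theorem}[Superpolynomial lower bound in general norms]\label{thm:main}
For every sufficiently large $n$, there are a norm $\nu$ on $\real^n$ and a finitely supported distribution of pairs $(\|\cdot\|,\OF)$, consisting of a norm on $\real^n$ and a map $\OF:\real^n\to\real^n$, with the following properties.
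\begin{enumerate}[(i)]
\item $\Lip(\Id-\OF)\le1-2^{-n}$ w.r.t.\ $\|\cdot\|$. In particular, $\OF$ is $2$-Lipschitz and strongly monotone with parameter $2^{-n}$. Its zero satisfies $\|x^*\|\le\sqrt n$.
\item $\|x\|\le\nu(x)\le(\log n)\|x\|$ for all $x$.
\item Every randomized algorithm that makes at most
\[
n^{\log n/(70\log\log n)}
\]
queries outputs a point $x$ with $\|x-x^*\|\le1/2$ with probability at most $1/n$. The same holds for the criterion $\|\OF(x)\|\le2^{-n-1}$.
\end{enumerate}
\end{theorem}
\begin{proof}
Set
\[
m=\lfloor\sqrt n\rfloor,\qquad k=\Big\lfloor\frac{\log n}{30\log\log n}\Big\rfloor,\qquad\eta=\frac1{1000(20k+1)},\qquad K=m^{3k+5}.
\]
The zero map on $(\real,|\cdot|)$ is a concealed family with parameters $(1,1,0,0)$. Apply Proposition~\ref{prop:amplify} to it $k$ times, with the same $\eta$ and $K$. The resulting parameters satisfy
\[
D=20k+1,\qquad\log\frac1\gamma\le15m\,3^k\log\frac1\eta,\qquad S\ge2m^k,\qquad\eps\le\frac{5m^{k+2}}K .
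\]
For large $n$ we have $D\le\log n$. Also $\gamma\ge2^{-n}$, since $3^k=n^{o(1)}$.

The dimensions satisfy $n_0=1$ and $n_i=C(n_{i-1}+2m)$. Thus $n_i+4m\le C(n_{i-1}+4m)$, and so $n_k\le5mC^k$. Since $C=\bigO(k^{13}\log m)$, for large $n$ we have $C\le(\log n)^{14}$ and $n_k\le5n^{1/2+14/30}\le n$. To reach dimension $n$, take the $\ell_1$-sum with $(\real^{n-n_k},\|\cdot\|_1)$, and let $\OT$ send the new coordinates to zero. Each query to the enlarged instance can be answered with one query to the original one. Setting $\OF=\Id-\OT$ gives (i) and (ii).

For large $n$, the number of queries in (iii) is at most $m^k<S$. By Lemma~\ref{lem:hard}(ii), the probability of success is at most $(2m^k+1)\eps\le m^{-k}\le1/n$. The statement about $\|\OF(x)\|$ follows from \eqref{eq:residual}.
\end{proof}

\begin{remark}[Methods that do not use the norm]
The forward step method converges without ever evaluating the norm. Theorem~\ref{thm:main} limits how far it can be accelerated. No method based on evaluations of $\OF$ has complexity $\operatorname{poly}(n,\log\kappa,\log(1/\eps))$ for all norms. This includes methods with adaptive step sizes, Anderson acceleration, quasi-Newton methods, and Newton's method with finite differences.
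\end{remark}

\begin{remark}[Scope of the lower bound]
In Theorem~\ref{thm:main} the norm is part of the instance, and its evaluations are counted. The theorem therefore bounds the running time of every algorithm that receives the operator and the norm as subroutines. It does not give a lower bound for a single fixed norm in the model of \citet{CLY24} and \citet{HLSW25}, where unlimited computation with the norm is free.
\end{remark}

\section{Conclusion}
We have shown that zeros of strongly monotone operators in general norms cannot be approximated with polynomially many evaluations of the operator and the norm. Monotonicity in a norm guarantees the convergence of the classical iterations. Polynomial-time solvability, as known for the $\ell_2$ and $\ell_\infty$ norms, requires further structure.

Three questions remain open: (i) whether a quasipolynomial algorithm exists for all norms, or the lower bound can be made exponential; (ii) whether a similar bound holds for operators and norms given by circuits, under cryptographic assumptions; and (iii) which explicit norms, such as the spectral norm on matrices, admit polynomial-time algorithms.

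\end{document}
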